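\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}

\title{On the stable birational type of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a very general hypersurface section, of degree at least $3$ and dimension at least $4$, of an arithmetically Cohen--Macaulay manifold of positive sectional genus. We show that the stable birational type of $X$ depends on all the moduli of $X$. For example, a very general intersection of two cubics, or of two quadrics and a cubic, is stably birational to at most countably many complete intersections of the same type. There is no restriction on the Fano index.
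\end{abstract}

\section{Introduction}

Two varieties are stably birational if they become birational after multiplication by suitable projective spaces. Shinder \cite{shinder} asked how the stable birational type varies in a family. For hypersurfaces of given degree and dimension, he showed that it is not constant as soon as one smooth member is stably irrational; see also \cite{schreieder}. That hypothesis is now known for cubic threefolds \cite{EGFS}, and in all degrees $\geq 4$ by Hotchkiss \cite{hotchkiss} and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}.

Nonconstancy says little about the size of a stable birational class. In dimension $3$, Voisin recently obtained a Torelli theorem.

\begin{theo}\label{theovoisin} \cite{voisin}
Within its family, a very general cubic threefold, quartic threefold or sextic double solid is determined by its stable birational type. For quartic double solids the same holds up to finitely many choices.
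\end{theo}

Her proof starts from the absence of a cohomological decomposition of the diagonal. This is stronger than the absence of a Chow decomposition \cite{ottem}, and the results of \cite{voisin} in dimension $\geq 4$ are conditional on it. For quartic fourfolds, for instance, it is shown there to imply that the stable birational class of a very general member is countable.

We prove such a statement unconditionally, in every dimension $\geq 4$, for most multidegrees. A complex variety is said to be defined over a subfield $k\subset\CC$ if it is obtained from a $k$-variety by extension of scalars.

\begin{theo}\label{theoci}
Let $X$ be a very general complete intersection of dimension $n\geq 4$ and multidegree $2\leq d_1\leq\dots\leq d_r$, with $d_r\geq 3$. Assume that $d_1\cdots d_{r-1}\geq 3$, or that $d_r$ is a composite number $\geq 6$.

(a) If $X$ is stably birational to a variety defined over an algebraically closed field $k\subset\CC$, then $X$ is defined over $k$.

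(b) Up to isomorphism, at most countably many smooth complete intersections of the same dimension and multidegree are stably birational to $X$.
\end{theo}

The first assumption holds for every multidegree with $r\geq 2$ other than $(2,d)$ and $(2,\dots,2)$. In particular it holds for $(3,3)$ and $(2,2,3)$, where no equation has degree greater than $3$. The variety in (a) is arbitrary, of any dimension. Taking $k=\overline{\QQ}$, we see that $X$ is not stably rational, and is not stably birational to the quotient of a linear representation of a finite group. For earlier stable irrationality results on complete intersections, we refer to \cite{NO}.

Theorem \ref{theoci} is a consequence of the following result. Here ``very general'' means that the coefficients of the equation are algebraically independent over a fixed countable field of definition of $Y$.

\begin{theo}\label{theomain}
Let $Y\subset\PP^N_\CC$ be a smooth arithmetically Cohen--Macaulay variety of dimension $n+1\geq 5$, whose curve sections have positive genus. Let $X$ be the intersection of $Y$ with a very general hypersurface of degree $d\geq 3$. If $X$ is stably birational to a variety defined over an algebraically closed field $k\subset \CC$, then $X$ is defined over $k$.
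\end{theo}

This applies for example to the Pl\"ucker embedding of any Grassmannian other than a projective space or a quadric.

\begin{rema}{\rm
The conclusion is weaker than that of Theorem \ref{theovoisin}: we get countability, not finiteness or uniqueness. We also say nothing about cubic hypersurfaces, for which $Y$ would have sectional genus $0$.}
\end{rema}

The proof does not use the Hodge structure of $X$. We degenerate $Y$ to the cone over a curve section $C$. Then $X$ degenerates to a variety $V$ fibered over $C$ in hypersurfaces of degree $d$. Over the non-closed field $\CC(C)$ we can obstruct cohomological decompositions of the diagonal of the generic fiber, in any dimension and even for $d=3$. Voisin's argument, which turns such an obstruction into a morphism of Hodge structures, is applied to these fibers.

Now suppose that $X$ moved in a nontrivial family of constant stable birational type. The limit of that family would be a nontrivial deformation of $V$. We show that this deformation is still fibered over $C$, and that the Hodge structures of its fibers do not move. The infinitesimal Torelli theorem then gives a contradiction.

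Several other ingredients have antecedents. Koll\'ar \cite[Section 5]{kollarzero} separates $R$-equivalence classes by specialization to a singular fiber. Nicaise and Ottem \cite{NO} use irrational strata of degenerations to study stable birational types. Fixed divisors are a basic invariant in equivariant birational geometry, see \cite{KPT}.

Section \ref{secdiag} constructs the obstruction over a field of Laurent series. In Section \ref{secstable} we show that a stable birational equivalence specializes to a map between the fibered limits which respects the fibrations (Proposition \ref{propspec}). Theorem \ref{theomain} is proved in Section \ref{sectorelli}, and Theorem \ref{theoci} in Section \ref{secci}. All fields have characteristic $0$.

\section{Decompositions of the diagonal over non-closed fields}\label{secdiag}

We fix $d\geq 3$, set $e=d-1$, and choose a prime $p$ dividing $e$. Let $F\subset\PP^{m+1}_K$ be a smooth hypersurface of degree $d$ over a field $K$. We put
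$$H(F)={\rm Ker}\bigl(H^m(F_{\overline K},\FF_p)\rightarrow H^{m+2}(\PP^{m+1}_{\overline K},\FF_p)\bigr),$$
and ignore Tate twists. Since $p$ does not divide $d$, this group is the reduction of the primitive lattice. It is nonzero, and the cup product is nondegenerate on it. An $m$-cycle $W$ on $F\times F$ defines a bilinear form on $H(F)$ by
$$b_W(x,x')=\int_W {\rm pr}_1^*x\cup{\rm pr}_2^*x'.$$
The form $b_\Delta$ of the diagonal is the cup product.

\begin{Defi}
An $m$-cycle on $F\times F$ is degenerate if none of its components dominates both factors. We say that $F$ satisfies $(*)$ if there is no degenerate cycle $W$, defined over $K$, such that $b_W=\lambda b_\Delta$ with $\lambda\in\FF_p^\times$.
\end{Defi}

When $m=0$, only the zero cycle is called degenerate. In a smooth family over a discrete valuation ring, specialization preserves degenerate cycles and the forms $b_W$. So $(*)$ passes from the special fiber to the generic fiber.

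\begin{prop}\label{propchain}
Let $k$ be algebraically closed. The hypersurface over $k((t))$ with equation
\begin{equation}\label{eqchain}
y_0^d+t\,y_0w_1^e+w_1w_2^e+\dots+w_mw_{m+1}^e=0
\end{equation}
satisfies $(*)$.
\end{prop}

For $0\leq j\leq m$, let $T_j\subset\PP^{j+1}$ be defined by
$$y_0^d+y_0y_1^e+\dots+y_jy_{j+1}^e=0.$$
It is smooth. Indeed, at a singular point the operators $y_i\partial_i$ show that every monomial vanishes. Hence $y_0=0$, and the partial derivatives then give $y_1=0$, $y_2=0$, and so on.

Put $M=e^{m+1}$, $a_0=0$ and $a_i=(-1)^{i-1}e^{m+1-i}$ for $i\geq 1$. The group $G=\mu_M$ acts on each $T_j$ by $y_i\mapsto\zeta^{a_i}y_i$.

\begin{lemm}\label{lemequiv}
Let $W$ be a degenerate $j$-cycle on $T_j\times T_j$, invariant under the diagonal action of $G$. If $b_W=\lambda b_\Delta$, then $\lambda=0$.
\end{lemm}

\begin{proof}[Proof of Proposition \ref{propchain}]
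Set $t=s^M$ and $y_i=s^{a_i}w_i$ for $i\geq1$. Over $k((s))$ this identifies (\ref{eqchain}) with $T_m$, and the Galois group acts on the special fiber through $G$. A degenerate cycle defined over $k((t))$ therefore specializes to a $G$-invariant degenerate cycle with the same bilinear form.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemequiv}]
We may work over $\CC$. We use induction on $j$, the case $j=0$ being trivial. Write $T=T_j$, and let $i:T'\hookrightarrow T$ be the hyperplane section $y_{j+1}=0$, so that $T'=T_{j-1}$. Some element of $G$ multiplies $y_{j+1}$ by a primitive $p$-th root of unity and fixes $y_0,\dots,y_j$. It generates a group $\mu\subset{\rm Aut}(T)$ of order $p$ which acts trivially on $T'$.

We use $\mu$-equivariant cohomology with $\FF_p$-coefficients. The normal bundle of $T'$ has first Chern class $h+v$, where $h$ is the hyperplane class and $v$ generates $H^2(B\mu)$. For $x,x'\in H(T')$ and a $\mu$-invariant $j$-cycle $Z$ on $T\times T$, put
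$$I_Z(x,x')=\int_Z{\rm pr}_1^*i_*x\cup{\rm pr}_2^*i_*x'\in H^2(B\mu).$$
The class $i_*x$ vanishes in ordinary cohomology, because $H^{j+1}(T)$ injects in $H^{j+3}(\PP^{j+1})$. In particular $h\cup x=0$. We evaluate $I_Z$ in three steps.

\medskip
{\it Step 1. $I_Z$ depends only on $b_Z$, and depends on it linearly.}

Let $U=\PP^{j+1}\setminus T$, with the $\mu$-fixed base point $(1:0:\dots:0)$. By the Gysin sequence, its reduced cohomology is $H(T)$, placed in degree $j+1$. The residue therefore defines a morphism
$$\rho:H(T)[-j]\rightarrow R\Gamma(T,\FF_p)$$
in the derived category of $\FF_p[\mu]$-modules. Integration over $Z$ is a morphism $R\Gamma(T\times T,\FF_p)\rightarrow\FF_p[-2j]$ in the same category. Its composite with $\rho\otimes\rho$ is a morphism between two modules placed in the same degree, so it equals $b_Z$.

The Gysin image of $i_*x$ in $H^{j+3}_\mu(\PP^{j+1})$ is zero, since it factors through the Gysin image of $x$ in the fixed hyperplane. So $i_*x$ is the residue of an equivariant class on $U$. Constant classes have zero residue, hence $i_*x=\rho(\xi)$ with $\xi\in H^1(\mu,H(T))$. Likewise $i_*x'=\rho(\xi')$, and $I_Z(x,x')=b_Z(\xi\cup\xi')$.

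\medskip
{\it Step 2. If $Z$ is supported on $T'\times T$ or on $T\times T'$, then $I_Z=0$.}

In the first case, $i^*i_*x=vx$ gives
$$I_Z(x,x')=v\int_Z{\rm pr}_1^*x\cup{\rm pr}_2^*i_*x'.$$
The last integral has degree $0$. It can thus be computed in ordinary cohomology, where $i_*x'=0$. The second case is symmetric.

\medskip
{\it Step 3. Assume that no component of $Z$ lies in $T'\times T'$. Blow up $T'\times T'$ in $T\times T$, intersect the strict transform of $Z$ with the exceptional divisor, and push forward to a $(j-1)$-cycle $Z_1$ on $T'\times T'$. Then $I_Z=b_{Z_1}\,v$.}

Let $Z_E$ be the intersection with the exceptional divisor. On that divisor, let $Q$ be the quotient of the rank $2$ normal bundle by the tautological line. The equivariant restriction of $[Z]$ to $T'\times T'$ is the pushforward of $(c_1(Q)+v)\cap Z_E$, by the excess intersection formula. For degree reasons, only the term $vZ_1$ pairs nontrivially with ${\rm pr}_1^*x\cup{\rm pr}_2^*x'$.

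\medskip
Now remove from $W$ the components contained in $T'\times T$ or in $T\times T'$, and call the result $Z$. Steps 1 and 2 give $I_Z=I_W=\lambda I_\Delta$. The construction of Step 3 sends $\Delta_T$ to $\Delta_{T'}$, so $b_{Z_1}=\lambda b_{\Delta_{T'}}$.

The cycle $Z_1$ is $G$-invariant. It is also degenerate: each component of $Z$ projects, in one of the factors, onto a proper subvariety of $T$ not contained in $T'$, and this subvariety meets $T'$ in dimension at most $j-2$. By induction, $\lambda=0$.
\end{proof}

\section{Stably birational varieties}\label{secstable}

Let $\kappa$ be algebraically closed, let $n\geq 4$, and write $N=n+c$. Let $C\subset\PP^c$ be a smooth connected curve of positive genus, embedded by a complete linear system. Consider the cone over $C$ in $\PP^N$, with vertex $\Lambda\cong\PP^{n-1}$. It is swept out by the spaces $\Pi_z=\langle\Lambda,z\rangle\cong\PP^n$, for $z\in C$. These are the fibers of the bundle $\PP(\cS)\rightarrow C$ of lines in $\cS=\OO_C^{\,n}\oplus\OO_C(-1)$.

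\begin{Defi}
A cone section is the image $V\subset\PP^N$ of an integral divisor $\widetilde V\in|\OO_{\PP(\cS)}(d)|$. We denote by $f:V\dashrightarrow C$ the projection, by $F_z\subset\Pi_z$ the fibers of $\widetilde V$, and by $F$ its generic fiber, a hypersurface over $\kappa(C)$. The cone section is admissible if

(i) $F$ is smooth, and each $F_z$ is smooth or has a single node;

(ii) $F$ satisfies $(*)$.
\end{Defi}

The divisor $\widetilde V$ meets $C\times\Lambda$ in $C\times Z$, where $Z=V\cap\Lambda$ is a hypersurface in $\Lambda$. Thus $Z$ has codimension $2$ in $V$, and it is a hyperplane section of every $F_z$.

We now degenerate the variety $X$ of Theorem \ref{theomain}. We may assume that $Y$ spans $\PP^N$. Let $k_0$ be a countable algebraically closed field of definition of $Y$. Choose coordinates $(x_0,\dots,x_c,w_1,\dots,w_n)$ over $k_0$ such that $C=Y\cap\{w=0\}$ is a smooth curve. We can write
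$$X=Y\cap\{P(tx,w)=0\},$$
where $t$ and the coefficients of the degree $d$ form $P$ are algebraically independent over $k_0$. From now on we embed $X$ in $\PP^N$ by $(tx:w)$, and we view it over the fraction field of $R_0=k_0(P)[t]_{(t)}$.

\begin{lemm}\label{lemmodel}
(a) The flat limit $V\subset\PP^N$ of $X$ at $t=0$ is a cone section over $C$. It is admissible over every algebraically closed extension $\kappa$ of $k_0(P)$.

(b) $X$ has a strictly semistable model over $R_0$ with special fiber $\widetilde V\cup V_\infty$, where $H^1(V_\infty,\OO)=0$.
\end{lemm}

\begin{proof}
(a) As $Y$ is arithmetically Cohen--Macaulay, the flat limit of its image under $(tx:w)$ is the cone over $C$. This cone is Cohen--Macaulay, and $C$ is projectively normal. So $V$ is the integral divisor cut out on the cone by $P$. Forms of degree $d$ restrict surjectively to each $\Pi_z$, and hypersurfaces with worse singularities than one node have codimension at least $2$. This gives (i).

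For (ii), choose linear forms $\ell_0,\ell_1$ in $x$ such that $\ell_1/\ell_0$ is a uniformizer at some point of $C(k_0)$. Put
$$P_0=\ell_0^d+\ell_1w_1^e+w_1w_2^e+\dots+w_{n-1}w_n^e.$$
Over the completion at that point, the generic fiber defined by $P_0$ is (\ref{eqchain}), with $m=n-1$. A cycle contradicting (ii) would be defined over $\kappa'(C)$, with $\kappa'$ finitely generated over $k_0(P)$. Choose a discrete valuation of $\kappa'/k_0$ for which $P$ reduces to $P_0$. Specializing the cycle contradicts Proposition \ref{propchain}.

(b) The formula $(tx:w)$ defines a morphism to $\PP^N$ from the blow-up of $Y\times\mathbb{A}^1$ along $C\times 0$. The central fiber of this blow-up is $\PP(\cS)\cup{\rm Bl}_CY$. By Bertini's theorem, the inverse image of $\{P=0\}$ is a strictly semistable model of $X$. Its component $V_\infty$ is the inverse image of $Z$ under the surjection $w:{\rm Bl}_CY\rightarrow\PP^{n-1}$. Since $n-1\geq3$, Kawamata--Viehweg vanishing gives $H^i({\rm Bl}_CY,\OO(-V_\infty))=0$ for $i\leq 2$. As $H^1(Y,\OO_Y)=0$, the claim follows.
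\end{proof}

Recall that $R$-equivalence on the $L$-points of a projective variety is the equivalence relation generated by the following one: two points are related if they are the images of $L$-points under one morphism from $\PP^1_L$. It is preserved by specialization in a projective scheme over a discrete valuation ring \cite{kollarzero,madore}. A point with values in a field is called dominant if it maps to the generic point.

\begin{lemm}\label{lemR}
Let $V$ be an admissible cone section, let $\ell=\kappa(V)$, and let $\eta\in V(\ell)$ be the generic point. Every $y\in V(\ell)$ which is $R$-equivalent to $\eta$ is dominant, satisfies $f(y)=f(\eta)$, and is $R$-equivalent to $\eta$ on $F$.
\end{lemm}

\begin{proof}
Suppose first that $y\in F(\ell)$ is $R$-equivalent to $\eta$ on $F$. Then $\Delta_F$ is rationally equivalent to the graph of $y$ plus a cycle not dominating the first factor. If $y$ were not dominant, this sum would be degenerate, against $(*)$. So $y$ is dominant, and in particular $y\notin\Lambda$.

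A morphism $\PP^1_\ell\rightarrow V$ passing through such a point does not factor through $\Lambda$. Its composite with $f$ is constant, as $C$ has positive genus, so it maps into $F$. The lemma follows by induction on the length of a chain.
\end{proof}

Let $\Phi:X'\times\PP^r\dashrightarrow X\times\PP^r$ be a birational map over a field $K$. For general $a,b\in\PP^r(K)$, put
\begin{equation}\label{eqphipsi}
\varphi={\rm pr}_X\circ\Phi(\cdot,a):X'\dashrightarrow X,\qquad
\psi={\rm pr}_{X'}\circ\Phi^{-1}(\cdot,b):X\dashrightarrow X'.
\end{equation}
Let $\eta'$ be the generic point of $X'$, and write $\Phi(\eta',a)=(\varphi(\eta'),b')$. The map $\Phi^{-1}$ is defined at this point, hence also at $(\varphi(\eta'),b)$ for general $b$. The line through $b'$ and $b$ shows that $\psi\varphi(\eta')$ is $R$-equivalent to $\eta'$.

\begin{prop}\label{propspec}
Let $R$ be a discrete valuation ring dominating $R_0$, with fraction field $K$ and algebraically closed residue field $\kappa$. Let $X'\subset\PP^N_K$ be a smooth variety whose flat limit is an admissible cone section $V'$, with base $C'$ and generic fiber $F'$. Assume that $X'$ is stably birational to $X_K$, and let $\varphi$ be as in (\ref{eqphipsi}). Then $\varphi$ specializes to a dominant rational map $\varphi_0:V'\dashrightarrow V$, and

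(a) $\varphi_0$ covers an isomorphism $C'\cong C$;

(b) the graph of $\varphi_0$ induces a nonzero map from the geometric primitive cohomology of $F'$ to the geometric cohomology of $F$.
\end{prop}

\begin{proof}
Let $\nu'$ be the valuation of $K(X')$ defined by $V'$, with residue field $\ell=\kappa(V')$. The reduction $y\in V'(\ell)$ of $\psi\varphi(\eta')$ is $R$-equivalent to the generic point. By Lemma \ref{lemR}, $y$ is dominant. Hence so are $\psi\varphi$ and $\varphi$, and we get finite extensions
$$K(X')\stackrel{\psi^*}{\longrightarrow}K(X)\stackrel{\varphi^*}{\longrightarrow}K(X').$$
Let $\nu$ be the restriction of $\nu'$ to $K(X)$. On residue fields we get finite extensions
\begin{equation}\label{eqfields}
\ell\longrightarrow\kappa(\nu)\longrightarrow\ell,
\end{equation}
whose composite is $y^*$. By Lemma \ref{lemR}, this composite is the identity on $\kappa(C')$. The valuation $\nu$ is divisorial, since $\kappa(\nu)$ has transcendence degree $n$ over $\kappa$.

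We claim that $\kappa(\nu)$ is not of the form $E(s)$, with $\kappa\subset E$ and $s$ transcendental over $E$. Otherwise $E$ would contain $\kappa(C')$, because $C'$ has positive genus. The point $y$ would come from a morphism $\PP^1_E\rightarrow F'$, so it would be $R$-equivalent to a point of $F'(E)$. Such a point is not dominant, as $E$ has transcendence degree $n-2$ over $\kappa(C')$. This contradicts Lemma \ref{lemR}.

Pull back the model of Lemma \ref{lemmodel}(b) to $R$ and resolve it in the usual way. The result is a regular model whose special fiber consists of $\widetilde V$, $V_\infty$ and some $\PP^1$-bundles over $\widetilde V\cap V_\infty$. By Abhyankar's theorem \cite[VI.1.2]{kollarbook}, every exceptional divisor over a regular scheme is ruled. So $\nu$ is the valuation of $\widetilde V$ or of $V_\infty$. The second case is impossible, because $V_\infty$ does not dominate a curve of positive genus.

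Thus $\kappa(\nu)=\kappa(V)$, and (\ref{eqfields}) says that $\varphi$ and $\psi$ specialize to dominant maps $\varphi_0:V'\dashrightarrow V$ and $\psi_0:V\dashrightarrow V'$. The general fibers of $V$ and $V'$ have no nonzero holomorphic $1$-forms, so both maps descend to the base curves. The composite $C'\rightarrow C\rightarrow C'$ is the identity, which proves (a).

For (b) we argue as in \cite[Section 3]{voisin}. Since $y$ is $R$-equivalent to the generic point on $F'$, the graphs of the induced maps on generic fibers satisfy
$$\Gamma_{\psi_0}\circ\Gamma_{\varphi_0}=\Delta_{F'}-W\quad{\rm in}\ {\rm CH}_{n-1}(F'\times F'),$$
with $W$ degenerate. If $\Gamma_{\varphi_0}$ annihilated the primitive cohomology, we would have $b_W=b_\Delta$, against $(*)$.
\end{proof}

\section{Application of the infinitesimal Torelli theorem}\label{sectorelli}

We need two facts about deformations of cone sections. We state them and deduce Theorem \ref{theomain} before proving them.

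\begin{prop}\label{propdeform}
Let $S$ be a discrete valuation ring containing $\kappa$, and let $C$ be a curve over $\kappa$. Let $\cV\subset\PP^N_S$ be a flat family whose geometric special fiber is an admissible cone section $V$ with base $C$. Let $g:\cV\dashrightarrow C_S$ be a rational map which restricts on $V$ to $f$, up to an automorphism of $C$. Then the geometric generic fiber of $\cV$ is an admissible cone section with base $C$ and projection $g$.
\end{prop}

The embedding of $C$ is allowed to vary, here and in the next statement.

\begin{prop}\label{proptorelli}
Let $(V_b)_{b\in B}$ be a family of cone sections satisfying (i), with fixed base curve $C$, parameterized by a smooth connected complex variety. Assume that, for very general $z\in C$, the variation of Hodge structure $b\mapsto H^{n-1}(F_{b,z},\QQ)_{\rm prim}$ is constant on the open set where $F_{b,z}$ is smooth. Then the $V_b$ are projectively equivalent.
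\end{prop}

\begin{proof}[Proof of Theorem \ref{theomain}]
We may assume that $k$ is countable. Suppose that $X$ is not defined over $k$. Let $\cL$ be the smallest closed subvariety of ${\rm Hilb}(\PP^N)$ which is defined over $k$ and contains the ${\rm PGL}_{N+1}$-orbit of $[X]$. It is irreducible and ${\rm PGL}_{N+1}$-stable. Its geometric generic member is stably birational to the given $k$-variety, hence to $X$ after extension of scalars. A dense orbit in $\cL$ would contain both $[X]$ and a $k$-point. So the generic orbit has dimension less than ${\rm dim}\,\cL$.

\medskip
{\it The limit of $\cL$.} Choose a finitely generated extension of $k_0(P,t)$ in $\CC$ over which $\cL$ is defined, and a discrete valuation on it extending the $t$-adic one. Let $R$ be a strict henselization of the valuation ring. Its residue field $\kappa$ is countable and algebraically closed.

The closure $\overline\cL$ of $\cL$ in ${\rm Hilb}(\PP^N_R)$ contains $[V]$. Let $\cL_0$ be a component of its special fiber through $[V]$. Then ${\rm dim}\,\cL_0={\rm dim}\,\cL$. Orbit dimensions do not increase under specialization, so the general members of $\cL_0$ are not all projectively equivalent. We will contradict this.

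Choose a proper, surjective and generically finite morphism $\cL'\rightarrow\overline\cL$, with $\cL'$ integral and regular, such that the generic member $X'$ is stably birational to $X$ over the function field of $\cL'$. We may assume that the reduced components of the special fiber of $\cL'$ are smooth. Let $B$ be one which maps onto $\cL_0$, and let $o\in B$ be a closed point above $[V]$. Fix $\varphi:X'\dashrightarrow X$ as in (\ref{eqphipsi}).

\medskip
{\it The fibration extends over $B$.} Let $A=\OO_{\cL',o}$, with regular parameters $u,v_1,\dots,v_s$, where $u=0$ defines $B$. For large $l$, the sections of $\OO(l)$ on the universal family over $A$ form a free $A$-module, whose formation commutes with base change. We represent $\varphi$ by $N+1$ such sections, not all divisible by $u$. Their reductions modulo $u$ define a rational map $\varphi_B$ from the generic member over $B$ to $V$. Let $q$ be the minimum order at $o$ of the coordinates of these reductions.

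Consider the monomial valuation with weights $(q+1,1,\dots,1)$ on the parameters $(u,v_1,\dots,v_s)$. It is discrete, its ring dominates $R$, and the flat limit of $X'$ along it is $V$. We apply Proposition \ref{propspec} to a strict henselization of this ring. It shows that $\varphi$ specializes to a map $\varphi_0:V\dashrightarrow V$ covering an automorphism of $C$.

Multiples of $u$ have value greater than $q$, so they do not contribute to $\varphi_0$. Therefore $\varphi_0$ is also the specialization of $\varphi_B$ along the order of vanishing at $o$, which is a discrete valuation of $\kappa(B)$. Proposition \ref{propdeform} now applies, with $g=f\circ\varphi_B$. The geometric generic member over $B$ is thus an admissible cone section with base $C$.

\medskip
{\it The fibers do not move.} We can now apply Proposition \ref{propspec} a second time, to a strict henselization of $\OO_{\cL',B}$. Embed $\kappa$ in $\CC$, and replace $B$ by an \'etale cover of a dense open set. We obtain a family $(V_b)$ of cone sections satisfying (i), and algebraic correspondences inducing nonzero morphisms
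$$H^{n-1}(F_{b,z},\QQ)_{\rm prim}\rightarrow H^{n-1}(F_z,\QQ)$$
for general $(b,z)$.

For very general $z$, the hypersurface $F_z$ is generic over $\QQ$. So is $F_{b,z}$ for very general $b$, since the generic fiber of the family specializes to that of $V$. Their primitive Hodge structures are therefore simple, of the same rank greater than $1$. Hence these morphisms are isomorphisms onto $H^{n-1}(F_z,\QQ)_{\rm prim}$, which does not depend on $b$. By Proposition \ref{proptorelli}, the $V_b$ are projectively equivalent. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propdeform}]
We may assume that $S$ has algebraically closed residue field. After re-embedding the special fiber of $C_S$, we may also assume that $g$ restricts to $f$. Let $\cV^\circ$ be the smooth locus of $\cV/S$, with $Z$ removed. Its complement meets $V$ in dimension $n-2$. Since $C$ has positive genus, $g$ is a morphism on $\cV^\circ$ by \cite[VI.1.9]{kollarbook}.

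Let $z$ be a point of $C$ with values in a discrete valuation ring dominating $S$, and let $z_0$ be its reduction. The closure $\mathcal{F}_z$ of $g^{-1}(z)\subset\cV^\circ$ is flat. Its special fiber is generically reduced, with support the normal variety $F_{z_0}$. By Hironaka's lemma \cite[5.12.8]{EGA}, a generically reduced special fiber with normal support is reduced, so it equals $F_{z_0}$.

By semicontinuity of $h^0(\OO(1))$, the generic fiber of $\mathcal{F}_z$ is a hypersurface of degree $d$ in some $\PP^n$, and this $\PP^n$ specializes to $\Pi_{z_0}$. Taking linear spans thus defines a rational map from $C_S$ to the Grassmannian whose graph is quasi-finite over $C_S$. By Zariski's main theorem it is a morphism. We obtain an exact sequence of vector bundles on $C_S$,
$$0\rightarrow\cS\rightarrow\OO^{N+1}\rightarrow\mathcal{Q}\rightarrow0,$$
with special fibers $\cS_0=\OO_C^{\,n}\oplus\OO_C(-1)$ and $\mathcal{Q}_0=T_{\PP^c}(-1)_{\mid C}$.

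For general points $z_1,\dots,z_{c-1}$ of $C$, there is an exact sequence
$$0\rightarrow\bigoplus_i\OO_C(z_i)\rightarrow\mathcal{Q}_0\rightarrow\OO_C(1)(-z_1-\dots-z_{c-1})\rightarrow0,$$
dual to the one in \cite[Section 1.4]{laz}. The genus being positive, it gives $h^0(\mathcal{Q}_0)\leq c+1$. The same bound holds on the generic fiber, so $h^0(\cS)\geq n$ there. As $h^0(\cS_0)=n$, we conclude that $\cS=\OO^n\oplus L^{-1}$ over $C_S$, where $\OO^n$ is a constant subbundle of $\OO^{N+1}$.

The map to $\PP^c$ given by $L$ is an embedding by a complete linear system, since this holds on the special fiber. Hence the generic fiber $V_1$ of $\cV$ is the image of an integral divisor $\widetilde V_1\subset\PP(\cS)$ of degree $d$ on the fibers. The new vertex is not contained in $V_1$, because $\Lambda\not\subset V$. So $\widetilde V_1$ misses a section $C\times\{x\}$, on which $\OO(1)$ is trivial. Therefore $\widetilde V_1\in|\OO(d)|$.

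Each fiber of $\widetilde V_1$ specializes to a fiber of $\widetilde V$, which gives (i). Condition (ii) follows by specialization of cycles, over finite extensions of $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proptorelli}]
We first note that a hypersurface $\{Q=0\}\subset\PP^n$ of degree $d$ with at most one node has no nonzero projective vector field. By Euler's formula, such a field gives a relation $\sum\ell_i\partial_iQ=0$ with linear forms $\ell_i$. In general coordinates, $\partial_1Q,\dots,\partial_nQ$ define a finite scheme $\Sigma$, and $\partial_0Q$ cuts out a subscheme of $\Sigma$ of length at most $1$. So $\ell_0$ vanishes on a subscheme of colength at most $1$. By the Cayley--Bacharach theorem it vanishes on $\Sigma$, hence $\ell_0=0$. The other $\ell_i$ vanish too, since a regular sequence of forms of degree $d-1\geq2$ has no linear syzygy.

Let $\pi:\widetilde\cV\rightarrow C\times B$ be the family of the $F_{b,z}$, with normal bundle $\mathcal{N}$ in $\PP(\cS)$. By the above, the map
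$$\mathfrak{pgl}(\cS)\rightarrow\pi_*\mathcal{N}$$
is injective on each fiber, so its cokernel is locally free. Let $\xi$ be a local vector field on $B$. The obstruction to lifting $\xi$ to a vector field on $\PP(\cS)$ tangent to $\widetilde\cV$ is a section of this cokernel. Its value at $(z,b)$ is the Kodaira--Spencer class of $F_{b,z}$ in the direction $\xi$.

The infinitesimal Torelli theorem holds for smooth hypersurfaces of degree and dimension at least $3$ \cite{griffiths}. So the obstruction vanishes on a dense set, hence everywhere, and $\xi$ has a unique lift. Integrating the lifts, we get isomorphisms
$$(\PP(\cS_b),\widetilde V_b)\cong(\PP(\cS_{b'}),\widetilde V_{b'})$$
over $C$. Each comes from an isomorphism $\cS_b\otimes \mathcal{M}\cong\cS_{b'}$, with $\mathcal{M}$ a line bundle of degree $0$. Comparing the subbundles of maximal slope shows that $\mathcal{M}$ is trivial. As $V_b$ is embedded by $H^0(C,\cS_b^*)$, the varieties $V_b$ and $V_{b'}$ are projectively equivalent.
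\end{proof}

\section{Complete intersections}\label{secci}

\begin{proof}[Proof of Theorem \ref{theoci}]
(a) Let $Y$ be defined by the first $r-1$ equations of $X$. If $d_1\cdots d_{r-1}\geq3$, the curve sections of $Y$ have positive genus, and Theorem \ref{theomain} applies with $d=d_r$.

If $d_r\geq6$ is composite, write $d_r=ad$ with $a\geq2$ and $d\geq3$. The $a$-th Veronese embedding of $Y$ is arithmetically Cohen--Macaulay. Its curve sections are cut out on $Y$ by $n\geq4$ forms of degree $a$, so they have positive genus. In this embedding $X$ is a very general section of degree $d$, and Theorem \ref{theomain} applies again.

(b) Smooth complete intersections of the given type have an irreducible coarse moduli space $\mathfrak{M}$, an algebraic space of finite type over $\overline\QQ$ \cite{benoist}. Such a variety is defined over an algebraically closed field $k\subset\CC$ exactly when its moduli point is. Let $X'$ be a member stably birational to $X$. Let $k_X$ and $k_{X'}$ be the algebraic closures in $\CC$ of the residue fields of the two moduli points.

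By (a), $k_X\subset k_{X'}$. The first field has transcendence degree ${\rm dim}\,\mathfrak{M}$, and the second has transcendence degree at most ${\rm dim}\,\mathfrak{M}$. They are therefore equal, and $[X']$ belongs to the countable set $\mathfrak{M}(k_X)$.
\end{proof}

\begin{rema}{\rm
The argument compares the Hodge structures of the fibers $F_z$, not those of $X$ and $X'$. It does not decide whether $X$ has a cohomological decomposition of the diagonal. To replace countability by uniqueness, one would also have to control the degeneration of an isolated partner $X'$, whose limit need not be a cone section.}
\end{rema}

\end{document}
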